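\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Jac}{\mathrm{Jac}\,}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\isom}{\mathrm{Isom}}
\newcommand{\e}{\varepsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Maximal volume representations of rank one lattices in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a complete locally symmetric $k$-manifold of finite volume whose largest sectional curvature is $-1$. Let $\rho$ be a representation of $\pi_1(M)$ into the isometry group of any Hadamard manifold of curvature at most $-1$. We show that $\vol(\rho)\leq\vol(M)$, with equality exactly for fuchsian representations, when $M$ is real hyperbolic with $k\geq3$, and when $M$ is complex or quaternionic hyperbolic and $k$ exceeds an absolute constant. In particular, if such an $M$ is closed, its locally symmetric metric has the largest volume among all metrics of curvature at most $-1$.
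\end{abstract}

\section{Introduction}\label{intro}

This paper extends volume rigidity of representations to all but finitely many rank one geometries, with only an upper curvature bound on the target. Locally symmetric metrics are scaled so that their largest sectional curvature is $-1$.

\begin{theorem}\label{mainthm}
There is an absolute constant $k_0$ with the following property. Let $M$ be an oriented, connected, complete $k$-manifold of finite volume which is either real hyperbolic with $k\geq3$, or complex or quaternionic hyperbolic with $k\geq k_0$. Let $X$ be a complete, simply connected Riemannian manifold of dimension $n\geq k$ and sectional curvature at most $-1$. Then every representation $\rho:\pi_1(M)\to\isom(X)$ satisfies
\[ \vol(\rho)\leq\vol(M). \]
Equality holds if and only if $\rho$ is fuchsian, that is, there is a $\rho$-equivariant, totally geodesic, isometric embedding $\widetilde M\to X$.
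\end{theorem}

\begin{corollary}\label{maxvol}
Let $M$ be as in Theorem~\ref{mainthm} and closed. Let $f:M\to N$ be a continuous map to a closed, connected, oriented $k$-manifold of sectional curvature at most $-1$. Then $|\deg f|\,\vol(N)\leq\vol(M)$, with equality if and only if $f$ is homotopic to a Riemannian covering. In particular, among the metrics of curvature at most $-1$ on $M$, the locally symmetric one is, up to isometry, the unique metric of largest volume.
\end{corollary}

Indeed, every $f_*$-equivariant map of universal covers descends to a map homotopic to $f$, so $|\deg f|\,\vol(N)\leq\vol(f_*)$.

When $M$ and $X$ are both real hyperbolic, Theorem~\ref{mainthm} is the theorem of S.~Francaviglia and B.~Klaff~\cite{FK}, which builds on work of Goldman, Gromov, Thurston and Dunfield~\cite{Dun}. A cohomological proof for $k=n$ is in~\cite{BBI} and an asymptotic version is in~\cite{FS}. The case where $M$ and $X$ are both complex, or both quaternionic, hyperbolic is treated by G.~Besson, G.~Courtois and S.~Gallot~\cite{BCG99,BCG07} and by A.~Savini~\cite{Sav}.

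For a general target, the best estimate we know of comes from the real Schwarz lemma of~\cite{BCG99}. For closed $M$ it gives
\begin{equation}\label{bcgbound}
\vol(\rho)\leq\Big(\frac{h}{k-1}\Big)^k\vol(M),
\end{equation}
where $h$ is the volume entropy of $M$. This is sharp if $M$ is real hyperbolic, and there our only addition is the treatment of cusps. In the complex and quaternionic cases the factor in~(\ref{bcgbound}) tends to $e$ and $e^3$ respectively as $k\to\infty$. The main point of Theorem~\ref{mainthm} is to replace it by the optimal constant~$1$. The harmonic map rigidity theorems for these lattices~\cite{Cor,Her,YZ,MSY} need a sign on the complexified curvature of $X$, as provided by $1/4$-pinching, so they do not apply here.

Our tool is a map which lies between the natural map of~\cite{BCG95,BCG99} and the harmonic map. It is a harmonic map with potential in the sense of~\cite{FR}, the potential being a large multiple of the barycenter functional. Comparing $X$ with real hyperbolic space discards two non-negative terms of its Bochner formula. We show that, in the directions where $M$ has curvature $-4$, these terms are determined up to a divergence and an error which can be absorbed in high dimension. One of the two identities used is a variable-coefficient form of the Matsushima-type formulas of~\cite{MSY}. The principle that an upper curvature bound alone can detect these directions goes back to Pansu~\cite{Pan} and Hamenst\"adt~\cite{Ham}, who used it to bound entropy.

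We expect Theorem~\ref{mainthm} to hold for every rank one manifold of dimension at least three, but we do not prove this. The complex and quaternionic hyperbolic spaces of dimension less than $k_0$ and the Cayley plane remain open. The constant $k_0$ is effective but very large, and we have not computed it.

Section~\ref{defs} fixes the definitions. Section~\ref{natural} studies natural maps and settles the real hyperbolic case. The other cases are proved in Section~\ref{compact} for closed manifolds and in Section~\ref{finitevolume} for manifolds with cusps. Both rest on a pointwise inequality whose proof occupies Section~\ref{bochner}.

\section{Definitions and notation}\label{defs}

We write $M=\Gamma\backslash Y$, where $Y$ is the hyperbolic space of real dimension $k\geq3$ over the reals, complex numbers or quaternions $\K$. We put
\[ \nu=\dim_{\mathbb R}\K-1,\qquad h=k-1+\nu,\qquad r=k-1+3\nu, \]
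so that $Y$ has Ricci curvature $-r$. We fix a smooth proper function $t:M\to[0,\infty)$ which, far out in each cusp, is minus a Busemann function of that cusp.

For a linear map $L$, we denote by $|L|$, $\|L\|$ and $\|L\|_1$ the Hilbert--Schmidt norm, the operator norm and the sum of the singular values. For a map $F:Y\to X$, the singular values of $dF$ are $\lambda_1,\dots,\lambda_k$, and $\Jac F=\prod\lambda_i$. Our Laplacian is $\Delta=\dv\nabla$.

\begin{defn}[Pseudo-developing maps]
A \emph{pseudo-developing map} for $\rho$ is a piecewise $C^1$, $\rho$-equivariant map $D:Y\to X$. Its \emph{volume} is $\vol(D)=\int_M\Jac D$. It \emph{properly ends} if the $(k-1)$-volume of its restriction to $\{t=R\}\subset M$ tends to $0$ as $R\to\infty$.
\end{defn}

\begin{defn}[Volume of a representation]
The number $\vol(\rho)$ is the infimum of the volumes of the properly ending pseudo-developing maps for~$\rho$.
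\end{defn}

\begin{remark}\label{coning}
For closed $M$ this is the definition of~\cite{FK}. At a cusp, \cite{FK} asks instead that $D$ tend to a fixed point or an invariant geodesic of the peripheral group. Such a point or geodesic exists, as that group is amenable. Cut $D$ along $\{t=R\}$ and join the cross-section to that point or geodesic by shortest paths (rays, for an ideal point). The normal Jacobi fields of this cone satisfy $|J|'\geq\tanh(s)|J|$ at distance $s\leq\infty$ from its tip. Hence the volume of the cone is at most the $(k-1)$-volume of the cross-section. So the volume defined in~\cite{FK} is at most ours, and it too satisfies the inequality of Theorem~\ref{mainthm}, with equality only for fuchsian representations.
\end{remark}

We call $\rho$ \emph{elementary} if its image fixes a point of $X\cup\partial X$ or preserves a geodesic.

\begin{lemma}\label{easy}
If $\rho$ is elementary then $\vol(\rho)=0$. If $\rho$ is fuchsian then $\vol(\rho)=\vol(M)$.
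\end{lemma}

\begin{proof}
If $\rho$ preserves a point of $X$ or a geodesic, take a map into it. If $\rho$ fixes $\xi\in\partial X$, take any smooth equivariant map and push it a distance $s(t)\geq0$ towards $\xi$. For $j\geq2$, the $j$-dimensional Jacobians of the result are at most $A(t)(1+|s'(t)|)e^{-s(t)}$, for a continuous function $A$ independent of $s$. Choosing $e^{-s(t)}=\int_t^\infty\delta$ with $\delta$ a small enough positive function, we make them uniformly as small as we wish.

If $\rho$ is fuchsian, the embedding properly ends and has volume $\vol(M)$. Let $D$ be any properly ending map. Nearest point projection does not increase volumes, so we may assume that $X=Y$. Cutting at $t=R$ and coning to the parabolic fixed points gives a map $M\to M$ which is properly homotopic to the identity, hence onto. Letting $R\to\infty$ we get $\vol(D)\geq\vol(M)$.
\end{proof}

From now on $\rho$ is non-elementary.

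\medskip\noindent\emph{The boundary of $Y$.}
For $\theta\in\partial Y$ let $B_\theta$ be the Busemann function vanishing at a basepoint $O$, and let $z=\nabla B_\theta$. Let $\Pi$ be the orthogonal projection onto the $\nu$-dimensional space $\K z\cap z^\perp$. It is a quadratic function of $z$ with parallel coefficients, and
\begin{equation}\label{model}
\nabla z=I-z\otimes z+\Pi,\qquad R^Y(v,z)z=-4v\ \ (v\in\mathrm{im}\,\Pi),\qquad\dv\Pi=-2\nu z.
\end{equation}
The last formula follows from the first and from $\dv\nabla z=\nabla\Delta B_\theta-rz=-rz$.

The visual probability measures are $\mu_x=e^{-hB_\theta(x)}\mu_O$, and the density is harmonic in $x$. We write $\E$ for the integral against $\mu_x$ or a power of $\mu_x$; primes refer to a second variable $\theta'$. Under $\mu_x$ the vector $z$ is uniformly distributed on the unit sphere of $T_xY$. In particular $\E[z\otimes z]=I/k$ and $\E\,\Pi=\nu I/k$.

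\medskip\noindent\emph{The boundary of $X$.}
A non-elementary representation admits a measurable equivariant map $\partial Y\to\partial X$, $\theta\mapsto\hat\theta$ \cite[Corollary 3.2]{BM}. As $\Gamma$ is ergodic on $\partial Y\times\partial Y$, we have $\hat\theta\neq\hat\theta'$ almost everywhere. Let $b$ be the Busemann function of $\hat\theta$ vanishing at a basepoint of $X$, and let $u=\nabla b$. The function $b$ is $C^2$ \cite{HI}. Its Hessian is locally bounded, uniformly in $\theta$, and
\begin{equation}\label{hess}
\nabla^2b\geq I-u\otimes u.
\end{equation}
For $y\in X$, let $d_y(\xi,\xi')=e^{-(\xi|\xi')_y}$ be Bourdon's metric on $\partial X$ \cite{Bou}. It is at most $1$, with equality when $y$ lies on the geodesic from $\xi$ to $\xi'$. Abbreviating $d_y(\hat\theta,\hat\theta')$ to $d_y$, we have
\begin{equation}\label{visual}
|u(y)-u'(y)|\leq2d_y,\qquad d_y\,e^{(b(y)+b'(y))/2}\ \text{ is independent of }y.
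\end{equation}

\begin{lemma}\label{criterion}
Let $F:Y\to X$ be $C^1$ and equivariant. Suppose that $dF$ is everywhere isometric and that $u(F(x))=dF_x(z)$ for almost all $(x,\theta)$. Then $\rho$ is fuchsian.
\end{lemma}

\begin{proof}
For almost every $\theta$ we have $\nabla(b\circ F)=z$, so $b\circ F-B_\theta$ is constant. Thus $d(F(x),F(x'))\geq|B_\theta(x)-B_\theta(x')|$ for a dense set of $\theta$, whence $d(F(x),F(x'))\geq d(x,x')$. As $F$ is $1$-Lipschitz, it preserves distances.
\end{proof}

\section{Natural maps and the real hyperbolic case}\label{natural}

For $0\leq\e\leq1/10$, $x\in Y$ and $y\in X$, we set
\[ \B^\e_x(y)=\E[\,b(y)+\e d_y\,],\qquad p(x,y)=\mu_x^2\{d_y<10^{-2}\}. \]
Thus $\B^0_x$ is the usual barycenter functional. The extra term makes it more convex when the vectors $u$ cluster near a line. By~(\ref{visual}), its gradient and Hessian are
\[ \nabla\B^\e_x=\E[(1-\e d_y)u],\qquad K=\E\Big[(1-\e d_y)\nabla^2b+\frac\e4d_y\,(u+u')\otimes(u+u')\Big]. \]

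\begin{lemma}\label{shadow}
Given $x\in Y$ and $y\in X$, there is $s_0$ such that $\la\nabla\B^\e_x,\nabla d(y,\cdot)\ra\geq1/2$ at all points at distance at least $s_0$ from $y$. If $p(x,y)\leq10^{-2}$, one can take $s_0=8$.
\end{lemma}

\begin{proof}
Let $d(y,y_1)=s$, and let $\Sigma$ be the set of $\theta$ for which $\la u,\nabla d(y,\cdot)\ra\leq0.9$ at $y_1$. By~(\ref{hess}), $(e^b)''\geq e^b$ along geodesics. So on $\Sigma$
\[ e^{b(y)-b(y_1)}\geq\cosh s-0.9\sinh s\geq e^s/20. \]
By~(\ref{visual}), $d_y\leq20e^{-s}$ on $\Sigma\times\Sigma$. Hence $\mu_x(\Sigma)\leq0.1$ for large $s$, and for all $s\geq8$ if $p(x,y)\leq10^{-2}$. The inner product is then at least $0.81-0.1-\e$.
\end{proof}

Since the law of $u$ has no atoms, $K$ is positive definite. So $\B^\e_x$ has a unique minimum point $F^\e(x)$. The map $F^\e$ is equivariant, and it is $C^1$ in $(x,\e)$ by the implicit function theorem. The map $F^0$ is the natural map of~\cite{BCG99}. By Lemma~\ref{shadow},
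\begin{equation}\label{near}
p(x,y)\leq10^{-2}\quad\Longrightarrow\quad d(F^\e(x),y)\leq8.
\end{equation}
Differentiating the equation $\nabla\B^\e_x=0$, we find, at $y=F^\e(x)$,
\[ K\circ dF^\e=A,\qquad\text{where}\quad Av=h\,\E\big[\la z-\e d_y(z+z'),v\ra\,u\big]. \]
Choose orthonormal families $v_i$ and $e_i$ with $dF^\e v_i=\lambda_ie_i$, and put $H_i=\E\la u,e_i\ra^2$. Then $H_i<1$ and $\sum H_i\leq1$. From~(\ref{hess}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{sing}
\begin{split}
(1-\e)(1-H_i)\lambda_i\leq\la Av_i,e_i\ra&\leq h\,\E[\la z,v_i\ra\la u,e_i\ra]+2\e h\sqrt{H_i/k}\\
&\leq(1+2\e)h\sqrt{H_i/k}.
\end{split}
\end{equation}

\begin{lemma}\label{regular}
There is an absolute constant $C$ such that, for $\e>0$:
\begin{enumerate}
\item if $p(x,o)\leq10^{-2}$ for some $o\in X$, then $\|dF^\e_x\|\leq C\sqrt k/\e$;
\item $\lambda_i\lambda_j\leq Ch^2/\e$ everywhere, for $i\neq j$. In particular $\Jac F^\e$ is bounded and $F^\e$ properly ends.
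\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa$ be the least eigenvalue of $K$ at $y=F^\e(x)$, with unit eigenvector $e$. Split $\partial Y$ into $\Sigma_+$ and $\Sigma_-$ according to the sign of $s=\la u,e\ra$. If $s$ and $s'$ have the same sign, then $(1-\e)(1-s^2)+\frac\e4d_y(s+s')^2\geq\frac\e4d_y$. Therefore
\begin{equation}\label{kappa}
\kappa\geq\frac\e4\int_{\Sigma_+^2\cup\Sigma_-^2}d_y\,d\mu_x^2.
\end{equation}
The domain of integration has measure at least $1/2$. In case~(1), (\ref{near}) and~(\ref{visual}) give $d_y\geq e^{-8}/100$ outside a set of measure $10^{-2}$. So $\kappa\geq\e/C$, and~(1) follows from $\|A\|\leq2h/\sqrt k$.

For~(2), put $\delta=\kappa/\e$. We claim that $\E|u\wedge u'|\leq C\delta$. We may assume that $\delta\leq10^{-2}$ and $\mu_x(\Sigma_+)\geq1/2$. By~(\ref{kappa}) and~(\ref{visual}) there is a unit vector $u_+$ with $\int_{\Sigma_+}|u-u_+|\leq16\delta$. The equation $\E[(1-\e d_y)u]=0$ then forces $\mu_x(\Sigma_-)\geq0.45-16\delta\geq1/4$. So there is also a unit vector $u_-$ with $\int_{\Sigma_-}|u-u_-|\leq32\delta$. Wedging the same equation with $u_-$ gives $0.45\,|u_+\wedge u_-|\leq48\delta$, and the claim follows.

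By the claim, the $2\times2$ minors of $A$ are at most $Ch^2\delta$. On the plane spanned by $e_i$ and $e_j$, the form $K$ has trace at least $0.9$, hence determinant at least $0.45\kappa$. This bounds $\lambda_i\lambda_j$. So all Jacobians of $F^\e$ of dimension at least two are bounded, and the volume of $\{t=R\}$ tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm} for real hyperbolic $M$]
We follow~\cite{BCG99,FK}. By \cite[Appendix B]{BCG95}, if $k\geq3$, $0\leq H_i<1$ and $\sum H_i\leq1$, then
\[ \prod_{i=1}^k\frac{\sqrt{H_i}}{1-H_i}\leq\Big(\frac{\sqrt k}{k-1}\Big)^k, \]
with equality only if every $H_i$ is $1/k$. As $h=k-1$, (\ref{sing}) gives $\Jac F^\e\leq(\frac{1+2\e}{1-\e})^k$. Lemma~\ref{regular} and dominated convergence now give
\[ \vol(\rho)\leq\lim_{\e\to0}\vol(F^\e)=\vol(F^0)\leq\vol(M). \]
If $\vol(\rho)=\vol(M)$, then $\Jac F^0=1$ everywhere. Hence $H_i=1/k$ and (\ref{sing}) is an equality for $\e=0$. This means that $\lambda_i=1$ and $\la u,e_i\ra=\la z,v_i\ra$, so $\rho$ is fuchsian by Lemma~\ref{criterion}. The converse is in Lemma~\ref{easy}.
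\end{proof}

\section{The compact case}\label{compact}

The argument in high dimension has three parts. We first use cross-ratios to define a function $P$ which measures how degenerate the boundary map looks from a point of $Y$. Where $P\geq1$, the natural map has small Jacobian. Where $P$ is not too large, we construct another map $F$ whose Jacobian is at most $1$ on average. Both maps contract strongly in the region between, so we can glue them there.

From now on $C$ denotes an absolute constant, and $k$ is as large as needed. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $k\to\infty$ and are uniform in $M$, $X$, $\rho$ and the point considered. We fix
\[ \e=10^{-9},\qquad\Lambda=k^{8/5}. \]
Note that $k^{3/2}(\log k)^2=o(\Lambda)$ and $\Lambda=o(k^2)$. Compactness of $M$ is used only in the last proof of this section. Define
\[ P(x)=10^6\,\mu_x^4\Big\{\frac{d_y(\hat\theta_1,\hat\theta_2)\,d_y(\hat\theta_3,\hat\theta_4)}{d_y(\hat\theta_1,\hat\theta_3)\,d_y(\hat\theta_2,\hat\theta_4)}<\frac14\Big\}. \]
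By~(\ref{visual}) this does not depend on $y$. It is smooth and $\Gamma$-invariant.

\begin{lemma}\label{Plemma}
\begin{enumerate}
\item The functions $P$ and $p(\cdot,y)$ have gradient $O(\sqrt k)$ and Laplacian $O(k^{3/2})$.
\item If $P(x)\leq7$, there is $o\in X$ with $p(x,o)\leq10^{-3}$.
\item If $P(x)\geq1$, then $\E|u(y)-Lz|^2\geq10\e$ for every $y\in X$ and every linear map $L:T_xY\to T_yX$ with $\|L\|\leq k^{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a fixed set $\Sigma\subset(\partial Y)^m$, the function $\mu_x^m(\Sigma)$ has gradient $-h\,\E[1_\Sigma\sum_iz_i]$ and Laplacian $h^2\,\E[1_\Sigma\sum_{i\neq j}\la z_i,z_j\ra]$. Now use $\E|\la z,v\ra|\leq k^{-1/2}$ for unit vectors $v$.

(2) Take five independent points with images $\xi_1,\xi_2,\xi_3,\xi,\xi'$. With probability at least $1-840\cdot10^{-6}$, all $120$ ordered quadruples have cross-ratio at least $1/4$. Fix distinct $\xi_1,\xi_2,\xi_3$ for which the conditional probability of this event is at least $1-10^{-3}$. Choose $o$ on the geodesic from $\xi_1$ to $\xi_2$ with $d_o(\xi_1,\xi_3)=d_o(\xi_2,\xi_3)$. On our event, $d_o(\xi,\xi_1)$ and $d_o(\xi,\xi_2)$ are within a factor $4$ of each other and have sum at least $1$. So both are at least $1/5$, and likewise for $\xi'$. Hence $d_o(\xi,\xi')\geq\frac14d_o(\xi,\xi_1)d_o(\xi',\xi_2)\geq10^{-2}$.

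(3) If the cross-ratio is less than $1/4$, one factor of its numerator is less than $1/2$. So with probability at least $10^{-6}/2$ we have $d_y<1/2$, and then $\la u,u'\ra>1/2$. Thus $\E\la u,e\ra^2\geq10^{-7}$ for some unit vector $e$, whereas $\E\la Lz,e\ra^2\leq k^{-1/2}$.
\end{proof}

\begin{lemma}\label{outer}
We have $\Jac F^\e\leq1/4$ on $\{P\geq1\}$, and $\|dF^\e\|_1\leq(1-\e/2)k$ on $\{1\leq P\leq7\}$.
\end{lemma}

\begin{proof}
Suppose $P(x)\geq1$. Applied to the isometry $L:v_i\mapsto e_i$, Lemma~\ref{Plemma}(3) gives $\E\la u,Lz\ra\leq1-5\e$. Summing~(\ref{sing}) over $i$, we get
\[ \sum(1-H_i)\lambda_i\leq\frac{1-3\e}{1-\e}\,h\leq(1-\e)k. \]
If also $P(x)\leq7$, then $\sum H_i\lambda_i\leq C\sqrt k$ by Lemmas~\ref{Plemma}(2) and~\ref{regular}(1). This proves the second assertion.

For the first, order the indices so that $H_1\geq H_2\geq\cdots$. Then $H_i\leq\min(1/2,1-H_1)$ for $i\geq2$, so (\ref{sing}) gives $\lambda_1\lambda_2\lambda_3\leq Ck^{3/2}$. Moreover $\prod_{i\geq4}(1-H_i)\geq e^{-2}$. By the inequality of arithmetic and geometric means,
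\[ \Jac F^\e\leq Ck^{3/2}\Big(\frac{(1-\e)k}{k-3}\Big)^{k-3}=o(1).\qedhere \]
\end{proof}

The second map will be a solution of
\begin{equation}\label{pde}
\tau(F)=\Lambda\,\E\,u,
\end{equation}
where $u$ is evaluated at $F(x)$, and the tension field $\tau(F)$ is the trace of $\beta=\nabla dF$. The right-hand side is a $C^1$ function of $(x,F(x))$. So $C^2$ solutions have third derivatives locally in every $L^s$, $s<\infty$, and the differential inequalities below hold almost everywhere and weakly. Writing $F_v=dF(v)$ and summing over an orthonormal basis $v_j$, the Weitzenb\"ock formula reads
\begin{equation}\label{weitz}
(\Delta dF)(v)=\Lambda\,\E\big[\nabla^2b\,(F_v)-h\la z,v\ra u\big]-rF_v-\sum_jR^X(F_v,F_{v_j})F_{v_j}.
\end{equation}

To measure $dF$ we use the functions
\[ S(\lambda)=\Big(\frac{1+\lambda^2}2\Big)^{-2/5},\qquad\phi(\lambda)=\frac53\Big[\Big(\frac{1+\lambda^2}2\Big)^{3/5}-1\Big],\qquad\sigma=\lambda\phi'-\phi-\frac{1+\phi'^2}2. \]
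Here $\phi'=\lambda S$ and $S/5\leq\phi''\leq S$. As $\phi$ is convex in $\lambda$ and concave in $\lambda^2$,
\begin{equation}\label{phi}
\log\lambda\leq\lambda-1\leq\phi(\lambda)\leq(\lambda^2-1)/2.
\end{equation}
Also $\sigma(1)=0$ and $\sigma'=\lambda\phi''(1-S)$. So $\sigma$ is comparable to $(\lambda-1)^2$ on $[0,2]$ and to $\lambda^{6/5}$ on $[2,\infty)$. For a map $F$ we put $g=dF^*dF$, we write $S$ for the endomorphism $((I+g)/2)^{-2/5}$, and we define
\[ \psi=\sum\phi(\lambda_i),\qquad w=u-dF(Sz),\qquad\Theta=\sum\sigma(\lambda_i)+\frac k2\,\E|w|^2. \]
By~(\ref{phi}), $\Jac F\leq e^\psi$ and $\|dF\|_1\leq k+\psi$. The function $\Theta$ is non-negative, and $\Theta\equiv0$ is exactly the hypothesis of Lemma~\ref{criterion}.

\begin{lemma}\label{mainlemma}
Let $F$ be an equivariant solution of~(\ref{pde}) on an invariant open set, with $|dF|^2\leq k^{13/8}$. Then:
\begin{enumerate}
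\item $\Delta\psi\geq\Lambda(\psi+\frac12\Theta-C)$;
\item there are a number $\Lambda_0=\Lambda+O(k)$, depending only on $Y$, and a continuous $\Gamma$-invariant vector field $W$ with locally integrable derivatives, such that
\[ \Delta\psi-\dv W-\tfrac12|W|^2\geq\Lambda_0\psi+\tfrac14\Lambda\Theta. \]
\end{enumerate}
\end{lemma}

The absence of a constant term in~(2) is what makes the final bound sharp. We prove the lemma in Section~\ref{bochner} and take it for granted until then.

We now construct $F$. Let $\bar P\geq P$ be a smooth function on $M$, with gradient $O(\sqrt k)$ and Laplacian $O(k^{3/2})$, such that $\{\bar P\leq7\}$ is compact. If $M$ is closed we take $\bar P=P$. Choose a regular value of $\bar P$ in $(6,7)$, and let $\Omega\subset Y$ be the corresponding open sublevel set. (Either $\Omega$ or $\partial\Omega$ may be empty.) Fix a smooth equivariant map within distance $1$ of $F^\e$. Among equivariant Sobolev maps which agree with it on $\partial\Omega$, minimize
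\[ \int_{\Gamma\backslash\Omega}\frac12|dF|^2+\Lambda\big(\B^0_x(F(x))-\min\B^0_x\big). \]

The potential is $\Gamma$-invariant and $C^2$. In the variable $y$ it is convex, $1$-Lipschitz, and grows linearly. So a minimizer $F$ exists by the direct method. Comparing $F$ with its radial contractions towards a point $y$ gives the weak inequality $\Delta d^2(F,y)\geq-2\Lambda d(F,y)$, so $F$ is locally bounded on $\overline\Omega$. By~\cite{SU1,SU2}, a bounded minimizer of the energy plus such a lower order term, with smooth boundary values and non-positively curved target, has no singular point in the interior or on the boundary. Thus $F$ is continuous on $\overline\Omega$ and is a $C^2$ solution of~(\ref{pde}) in $\Omega$.

\begin{lemma}\label{apriori}
\begin{enumerate}
\item $d(F,F^\e)\leq17$ on $\overline\Omega$.
\item $|dF|^2\leq C\Lambda\leq k^{13/8}$ on $\{\bar P\leq5\}$.
\item $\psi\leq-\e k$ on $\{P\geq2,\ \bar P\leq4\}$.
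\end{enumerate}
\end{lemma}

\begin{proof}
By a \emph{cut-off at $x_0$} we mean a smooth, compactly supported function $\zeta:Y\to[0,1]$ with $\zeta(x_0)=1$, $|\nabla\zeta|\leq C\sqrt k$ and $|\Delta\zeta|\leq Ck^{3/2}$. By Lemma~\ref{Plemma}(1), those needed below can be obtained as products of fixed smooth functions of $d(\cdot,x_0)$, $P$, $\bar P$ and $p(\cdot,o)$. Here $o$ is a point with $p(x_0,o)\leq10^{-3}$.

(1) Let $m$ be the maximum of $d(F,F^\e)$, attained at $x_0$, and suppose that $m>17$. Take a cut-off at $x_0$ supported in $\{p(\cdot,o)\leq10^{-2}\}$. On its support $d(F^\e,o)\leq8$, by~(\ref{near}). Consider $G=d(F,o)+17\zeta$ on $\overline\Omega\cap\mathrm{supp}\,\zeta$. We have $G(x_0)\geq m+9$, while $G\leq m+8$ where $\zeta=0$. So at a maximum point of $G$ we have $\zeta>0$ and $d(F,o)>9$, and this point is not on $\partial\Omega$. There, convexity of the distance and Lemma~\ref{shadow} give $\Delta G\geq\Lambda/2-Ck^{3/2}>0$, which is absurd.

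(2) This is a gradient estimate in the manner of~\cite{Ch}. Let $\bar P(x_0)\leq5$, and take a cut-off at $x_0$ supported in $\{p(\cdot,o)\leq10^{-2},\ \bar P\leq6\}$. On its support $d(F,o)\leq25$, so $\Delta d^2(F,o)\geq2|dF|^2-50\Lambda$. By~(\ref{weitz}),
\[ \tfrac12\Delta|dF|^2\geq|\beta|^2-r|dF|^2-\Lambda hk^{-1/2}|dF|. \]
The term $|\beta|^2$ absorbs the cross term in $\Delta(\zeta^2|dF|^2)$, and we obtain $\Delta(\zeta^2|dF|^2)\geq-C_1\Lambda(|dF|^2+k)$ with $C_1$ absolute. Hence $G=\zeta^2|dF|^2+C_1\Lambda d^2(F,o)$ satisfies
\[ \Delta G\geq C_1\Lambda(|dF|^2-k-50\Lambda). \]
At a maximum point of $G$ on $\mathrm{supp}\,\zeta$, either $\zeta=0$ or $|dF|^2\leq51\Lambda$. In both cases $G\leq C\Lambda$.

(3) On $\{P>1,\ \bar P<5\}$ we have $\|dF\circ S\|\leq C(1+|dF|)^{1/5}\leq k^{1/4}$. So $\Theta\geq5\e k$ by Lemma~\ref{Plemma}(3), and Lemma~\ref{mainlemma}(1) gives $\Delta\psi\geq\Lambda(\psi+2\e k)$. Given $x_0$ as in the statement, take a cut-off at $x_0$ supported in this set, and put $\Phi=k^{2-2\zeta}$. Then $\Delta\Phi\leq Ck^{3/2}(\log k)^2\Phi\leq\Lambda\Phi$. On the boundary of $\{\zeta>0\}$ we have $\psi+2\e k\leq k^2=\Phi$, by~(2) and~(\ref{phi}). The maximum principle gives $\psi(x_0)+2\e k\leq\Phi(x_0)=1$.
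\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm} for closed $M$ and $k\geq k_0$]
Let $V=\nabla\psi-W$. Since $\la\nabla\psi,V\ra\geq\frac12|V|^2-\frac12|W|^2$, Lemma~\ref{mainlemma}(2) gives, on $\{\bar P<5\}$,
\[ \dv(e^\psi V)\geq e^\psi\big(\tfrac12|V|^2+\Lambda_0\psi+\tfrac14\Lambda\Theta\big). \]
Let $\zeta$ be a fixed smooth function of $\bar P$, with values in $[0,1]$, equal to $1$ for $\bar P\leq3$ and to $0$ for $\bar P\geq4$. Multiplying by $\zeta^2$ and integrating by parts, we obtain
\begin{equation}\label{integrated}
\int_M\zeta^2e^\psi\big(\Lambda_0\psi+\tfrac14\Lambda\Theta\big)\leq2\int_M|\nabla\zeta|^2e^\psi.
\end{equation}
On $\{P\leq2\}$ we use $\psi e^\psi\geq e^\psi-1$. On $\{2<P\leq4\}$, both $|\psi|e^\psi$ and $|\nabla\zeta|^2e^\psi$ are $o(1)$ by Lemma~\ref{apriori}(3). Therefore, with all sets regarded in $M$,
\begin{equation}\label{inner}
\int_{\{P\leq2\}}\big(\Jac F-1+\tfrac15e^\psi\Theta\big)\leq\tfrac14\vol\{P>2\}.
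\end{equation}

Next let $s$ be a fixed smooth function of $\bar P$, with values in $[0,1]$, equal to $0$ for $\bar P\leq2$ and to $1$ for $\bar P\geq3$. Let $D(x)$ be the point at parameter $s(x)$ on the geodesic $[0,1]\to X$ from $F(x)$ to $F^\e(x)$, and let $D=F^\e$ outside $\Omega$. This map is $C^1$ and equivariant.

If $J$ is a linear family of Jacobi fields along a geodesic of $X$, then $\|J\|_1$ is convex along that geodesic. Indeed, for $\delta>0$ the function $\tr\sqrt{\delta+J^*J}$ is convex in $J$. So its second derivative is at least $\sum(\delta+|Jv_i|^2)^{-1/2}\la Jv_i,J''v_i\ra\geq0$, where the $v_i$ diagonalize $J^*J$; now let $\delta\to0$. It follows that
\begin{equation}\label{glue}
\|dD\|_1\leq(1-s)\|dF\|_1+s\|dF^\e\|_1+17|\nabla s|.
\end{equation}
On $\{2\leq P\leq3\}$ this is at most $(1-\e/3)k$, by Lemmas~\ref{outer} and~\ref{apriori}. There $\Jac D\leq(1-\e/3)^k\leq1/4$. With Lemma~\ref{outer}, we get $\Jac D\leq1/4$ on all of $\{P>2\}$. Adding~(\ref{inner}),
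\begin{equation}\label{final}
\vol(D)+\frac12\vol\{P>2\}+\frac15\int_{\{P\leq2\}}e^\psi\Theta\leq\vol(M).
\end{equation}
Thus $\vol(\rho)\leq\vol(M)$. If equality holds, the open set $\{P>2\}$ is empty, so $\Omega=Y$, and $\Theta\equiv0$. Then $\rho$ is fuchsian by Lemma~\ref{criterion}. The converse is in Lemma~\ref{easy}.
\end{proof}

\section{The finite-volume case}\label{finitevolume}

Suppose now that $M$ has cusps and $k\geq k_0$. We treat the far part of the cusps as if the boundary map were degenerate there. Fix a smooth function $\eta:\mathbb R\to[0,10]$ equal to $0$ on $(-\infty,0]$ and to $10$ on $[1,\infty)$. For large $R$, set
\[ \bar P=P+\eta(t-R). \]
Far out in the cusps $|\nabla t|=1$ and $|\Delta t|=h$, so $\bar P$ has the properties required in Section~\ref{compact}. We obtain maps $F_R$ and $D_R$ which satisfy Lemma~\ref{apriori}, (\ref{integrated}) and~(\ref{glue}). Since $D_R=F^\e$ on $\{t\geq R+1\}$, the map $D_R$ properly ends by Lemma~\ref{regular}.

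On $\{t\leq R\}$ we have $\bar P=P$, so the pointwise estimates leading to~(\ref{final}) are unchanged. On $\{t>R\}$ we have $\psi e^\psi\geq-1$ and $\Theta\geq0$. There, $|\nabla\zeta|^2e^\psi$ and $\Jac D_R$ are bounded in terms of $k$ alone, by Lemmas~\ref{regular} and~\ref{apriori} and by~(\ref{glue}). So, for a constant $C_k$ independent of $R$,
\[ \vol(D_R)+\frac12\vol\{P>2,\,t\leq R\}+\frac15\int_{\{P\leq2,\,t\leq R\}}e^\psi\Theta\leq\vol(M)+C_k\vol\{t>R\}, \]
where $\psi$ and $\Theta$ refer to $F_R$. Letting $R\to\infty$ gives $\vol(\rho)\leq\vol(M)$.

Suppose that equality holds. Then $P\leq2$ everywhere, and $\int_{\{t\leq R\}}e^\psi\Theta\to0$. On each compact subset of $Y$, the maps $F_R$ stay within distance $17$ of $F^\e$, and their differentials and tension fields are uniformly bounded. By elliptic estimates, a sequence of them converges in $C^1$ on compact sets to an equivariant map $Y\to X$. The limit has $\Theta\equiv0$, so $\rho$ is fuchsian by Lemma~\ref{criterion}. With Lemma~\ref{easy}, this reduces Theorem~\ref{mainthm} to Lemma~\ref{mainlemma}.

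\section{The Bochner inequality}\label{bochner}

It remains to prove Lemma~\ref{mainlemma}. We compute $\Delta\psi$ exactly, and obtain part~(1) by discarding its non-negative terms. This loses an amount of order $\Lambda$, which matters only where $g$ is close to the identity. There we recover the loss from two divergence identities.

\medskip\noindent\emph{Step 1: the formula for $\Delta\psi$.}
Put $q=dF^*u=\nabla(b\circ F)$. For each $\theta$, define quadratic forms on $TY$ by
\begin{align*}
\mathcal N(v,v)&=\nabla^2b\,(F_v,F_v)-|F_v|^2+\la q,v\ra^2,\\
\mathcal E(v,v)&=-\la R^X(F_v,F_z)F_z,F_v\ra-|F_v\wedge F_z|^2.
\end{align*}
Both are non-negative, because $X$ has curvature at most $-1$. As a function of the linear map $dF$, the quantity $\psi$ has gradient $dF\circ S$. So~(\ref{weitz}) gives
\begin{equation}\label{exact}
\Delta\psi=\mathcal Q+\Lambda Z_1+Z_2+\E\,\tr\big(S(\Lambda\mathcal N+k\mathcal E)\big),
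\end{equation}
where $\mathcal Q=\sum_j\psi''(\nabla_jdF,\nabla_jdF)$ and
\[ Z_1=\tr(Sg)-\E\la Sq,q\ra-h\,\E\la q,Sz\ra,\qquad Z_2=\tr(Sg)(\tr\,g-r)-\tr(Sg^2). \]
The sum of an even convex function over the singular values is a convex function of the matrix. Hence $\mathcal Q\geq0$. Applying the same fact to $\phi-c\lambda^2$ on a bounded interval, we see that $\mathcal Q\geq c|\beta|^2$ wherever $\|dF\|$ is bounded, with $c>0$ depending only on the bound.

Expanding $\E|w|^2$ gives $\tr(Sg)-k\,\E\la q,Sz\ra=\psi+\Theta$. Thus
\begin{equation}\label{Zone}
Z_1=\psi+\Theta-\E\la Sq,q\ra-(\nu-1)\,\E\la q,Sz\ra.
\end{equation}

\medskip\noindent\emph{Step 2: proof of (1).}
Since $|\phi|\leq C(\sqrt\sigma+\sigma)$, we have $|\psi|\leq C(\sqrt{k\Theta}+\Theta)$, and so
\begin{equation}\label{psismall}
k|\psi|=o(\Lambda)(1+\Theta).
\end{equation}
By hypothesis $\lambda_i^{6/5}\leq k^{39/40}$. Writing $S_i=S(\lambda_i)$, it follows that $\|Sg\|=o(k)$, and that each of $S_i\lambda_i^2$, $S_i^3\lambda_i^4$ and $S_i\lambda_i^2\phi(\lambda_i)$ is at most $C+o(k)\sigma(\lambda_i)$. From $q=gSz+dF^*w$ we get
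\[ \E\la Sq,q\ra\leq\frac2k\sum S_i^3\lambda_i^4+2\|Sg\|\,\E|w|^2\leq C+o(1)\Theta. \]
Also $|\E\la q,Sz\ra|=|\E\la u,u-w\ra|\leq2+2\Theta/k$.

Next, $S\lambda^2\leq\frac65\phi+2$, so $\tr(Sg)\leq2k$ when $\psi\leq0$. Using~(\ref{phi}),
\begin{align*}
Z_2=\sum_iS_i\lambda_i^2\Big(\sum_{j\neq i}(\lambda_j^2-1)-3\nu\Big)&\geq\sum_iS_i\lambda_i^2\big(2\psi-2\phi(\lambda_i)-9\big)\\
&\geq-4k|\psi|-Ck-o(k)\Theta.
\end{align*}
Together with~(\ref{Zone}) and~(\ref{psismall}), this yields an absolute constant $C_0\geq1$ with
\begin{equation}\label{crude}
\Lambda Z_1+Z_2\geq\Lambda(\psi+\Theta-C_0)-o(\Lambda)\Theta.
\end{equation}
Part~(1) follows from~(\ref{exact}) and~(\ref{crude}).

\medskip\noindent\emph{Step 3: localization.}
Let $U=\{\sum\sigma(\lambda_i)<4C_0\}$. Let $\chi\in[0,1]$ be a fixed smooth function of $\sum\sigma(\lambda_i)$, equal to $1$ where this sum is at most $2C_0$ and to $0$ where it is at least $3C_0$. Define
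\[ T_0=2I-S^{-1},\qquad T=\chi T_0,\qquad a_0=\Pi T_0\Pi,\qquad a=\chi a_0. \]
We have $S-a_0=(S-\Pi)S^{-1}(S-\Pi)\geq0$, so $a\leq S$. Therefore
\begin{equation}\label{keep}
\tr\big(S(\Lambda\mathcal N+k\mathcal E)\big)\geq\Lambda\,\tr(a\mathcal N)+k\,\tr(a\mathcal E).
\end{equation}

Until the end of Step~5 we work on $U$. There the $\lambda_i$ are bounded and $\sum(\lambda_i-1)^2\leq C\sum\sigma(\lambda_i)\leq C$. Consequently $|g-I|^2$, $|S-I|^2$ and $|T_0-I|^2$ are $O(\Theta)$, and $\mathcal Q\geq|\beta|^2/C$. Moreover $\sum\sigma'(\lambda_i)^2\leq C$, so $|\nabla_v\chi|\leq C|\beta(v,\cdot)|$. Since also $|\nabla_vT_0|\leq C|\nabla_vg|$, we obtain
\begin{equation}\label{gradT}
\|T\|\leq C,\qquad\|\nabla_vT\|\leq C|\beta(v,\cdot)|.
\end{equation}
The vector $\omega=q-z=dF^*w+(gS-I)z$ satisfies $\E|\omega|^2=O(\Theta/k)$.

With $v$ and $v'$ running over an orthonormal basis of $\K z$, put
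\[ \beta_1^2=\sum_v|\beta(v,\cdot)|^2,\qquad\beta_2^2=\sum_{v,v'}|\beta(v,v')|^2\leq\beta_1^2,\qquad\mathcal G=|\beta|^2+\Lambda\Theta. \]
Then $\E\beta_1^2\leq4|\beta|^2/k$. Next, $\beta_2^2$ is at most $C$ times the mean of $|\beta(v,v)|^2$ over the unit sphere of $\K z$. A random unit vector of a random $\K$-line is uniformly distributed, so
\[ \E\beta_2^2\leq C\,\E|\beta(z,z)|^2=C\,\frac{2|\beta|^2+|\tau(F)|^2}{k(k+2)}. \]
By~(\ref{pde}), $|\tau(F)|^2=\Lambda^2|\E w|^2\leq2\Lambda^2\Theta/k$. As $\Lambda=o(k^2)$, we conclude that
\begin{equation}\label{errors}
\E\beta_1^2=O(\mathcal G/k),\qquad\E\big(k\beta_2+\Lambda|w|+\Lambda|\omega|\big)^2=o(k\,\mathcal G).
\end{equation}

\medskip\noindent\emph{Step 4: two divergence identities.}
Let $v_1,\dots,v_\nu$ be an orthonormal basis of $\mathrm{im}\,\Pi$. By~(\ref{model}),
\[ \dv a=\ell(T)+\sum_\alpha\Pi(\nabla_{v_\alpha}T)v_\alpha,\qquad\text{where}\quad\ell(T)=\sum_\alpha(\nabla_{v_\alpha}\Pi)Tv_\alpha-2\nu\,\Pi Tz. \]
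We have $\ell(I)=\dv\Pi=-2\nu z$ and $\|\nabla_{v_\alpha}\Pi\|\leq C$. Differentiating $\Pi z=0$ gives $(\nabla_{v_\alpha}\Pi)z=-2v_\alpha$, so $\la\ell(T),z\ra=-2\,\tr(\Pi T)$.

Let $W_1=\E[aq]$. Since $az=0$, the derivative of the density $e^{-hB_\theta}$ does not contribute to $\dv W_1$. The Hessian of $b\circ F$ is $\mathcal N+g-q\otimes q+\la u,\beta\ra$. Hence
\[ \dv W_1=\E\big[\la\dv a,q\ra+\tr(a\mathcal N)+\tr(ag)-\la aq,q\ra+\la u,\tr(a\beta)\ra\big]. \]
In the last term we may replace $u$ by $w$, because $u-w$ is odd in $z$ and $a$ is even. In the term containing $\nabla T$ we use $\Pi q=\Pi\omega$ and~(\ref{gradT}). This gives
\begin{equation}\label{idone}
\E\,\tr(a\mathcal N)=\dv W_1+\chi Z_3+O\big(\E[\beta_1(|w|+|\omega|)]\big),
\end{equation}
where
\[ Z_3=\E\big[-\la\ell(T_0),q\ra-\tr(a_0g)+\la a_0\omega,\omega\ra\big]. \]

Next define $W_2$ by
\[ \la W_2,e\ra=\E\Big[\la F_{ae},\beta(z,z)\ra-\la z,e\ra\sum_\alpha\la F_{av_\alpha},\beta(v_\alpha,z)\ra\Big]. \]
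The integrand depends on $\theta$ only through $z$. Both the uniform measure on unit spheres and the map $z\mapsto\Pi$ are invariant under parallel transport. So we may compute $\dv W_2$ at a point as though $z$ and $\Pi$ were parallel there. The terms in which the derivative falls on $T$ or on $dF$ are $O(\E[\beta_1\beta_2])$. In the others we use the Ricci identity and~(\ref{model}):
\[ (\nabla_{v_\alpha}\beta)(z,z)-(\nabla_z\beta)(v_\alpha,z)=R^X(F_{v_\alpha},F_z)F_z+4F_{v_\alpha}. \]
The result is
\begin{equation}\label{idtwo}
\E\,\tr(a\mathcal E)=-\dv W_2+\chi Z_4+O(\E[\beta_1\beta_2]),
\end{equation}
where
\[ Z_4=\E\big[(4-\la gz,z\ra)\,\tr(a_0g)+\la a_0gz,gz\ra\big]. \]
Note that the error terms in~(\ref{idone}) and~(\ref{idtwo}) involve neither $R^X$ nor $\nabla^2b$. This is why no lower curvature bound is needed.

Set $W=\Lambda W_1-kW_2$, extended by zero outside $U$. The projection of a unit vector $e$ to $\K z$ has mean square at most $4/k$. Hence, by~(\ref{errors}),
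\[ |W|^2\leq\frac Ck\,\E(\Lambda|\omega|+k\beta_2)^2=o(\mathcal G). \]
Again by~(\ref{errors}), the error terms of~(\ref{idone}) and~(\ref{idtwo}), multiplied by $\Lambda$ and $k$ respectively, are $o(\mathcal G)$. The part $o(|\beta|^2)$ of $o(\mathcal G)$ is absorbed by $\mathcal Q$. So~(\ref{exact}) and~(\ref{keep}) give
\begin{equation}\label{assembled}
\Delta\psi-\dv W-\tfrac12|W|^2\geq\Lambda Z_1+Z_2+\chi(\Lambda Z_3+kZ_4)-o(\Lambda)\Theta.
\end{equation}
This also holds outside $U$, where $\chi$ and $W$ vanish.

\medskip\noindent\emph{Step 5: the remaining terms.}
For a function $Z$ on $U$ and a number $c$, write $Z\approx c$ if
\[ Z=c+c'\psi/k+O(\Theta/k) \]
for some number $c'=O(1)$ which depends only on $Y$ and on the expression defining $Z$. If $f$ is a fixed smooth function, then $f(\lambda)-f(1)-f'(1)\phi(\lambda)=O(\sigma(\lambda))$ for bounded $\lambda$. So $\frac1k\sum f(\lambda_i)\approx f(1)$. Such relations can be multiplied, because $\psi^2=O(k\Theta)$ on $U$. In particular
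\[ Z_2/k^2\approx1-r/k-1/k=-3\nu/k. \]
We also have
\[ \E\la\omega,z\ra=\E\la u,F_z\ra-1=\tfrac12\big(\tfrac1k\tr\,g-1-\E|u-F_z|^2\big)\approx0, \]
since $u-F_z=w+dF(S-I)z$.

Now expand~(\ref{Zone}), $Z_3$ and $Z_4$ about $q=z$ and $g=S=T_0=I$, using
\[ -\la\ell(T_0),q\ra=2\,\tr(\Pi T_0)+2\nu\la z,\omega\ra-\la\ell(T_0-I),\omega\ra. \]
Let $L$ stand for any of $g-I$, $S-I$, $T_0-I$. Apart from the constants, three kinds of terms occur.
\begin{itemize}
\item Terms linear in $\omega$. Their means are multiples of $\E\la\omega,z\ra\approx0$.
\item Terms linear in $L$. They are multiples of $\la Lz,z\ra$ or $\tr(\Pi L)$, so their means are multiples of $\frac1k\tr\,L\approx0$.
\item Terms bounded by $C$ times a product of two of the quantities $|\omega|$, $|Lz|$, $|L\Pi|$. Each of these quantities has mean square $O(\Theta/k)$.
\end{itemize}
Reading off the constants, we find
\[ Z_1-\psi-\Theta\approx-\nu,\qquad Z_3\approx\nu,\qquad Z_4\approx3\nu. \]

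\medskip\noindent\emph{Step 6: proof of (2).}
Where $\chi=1$, the constants $-\nu\Lambda$, $-3\nu k$, $\nu\Lambda$ and $3\nu k$ cancel, and
\[ \Lambda Z_1+Z_2+\Lambda Z_3+kZ_4=\Lambda_0\psi+\Lambda\Theta+O(k\Theta) \]
for a number $\Lambda_0=\Lambda+O(k)$ depending only on $Y$. At such points (\ref{assembled}) gives~(2).

Where $\chi<1$, we have $\Theta\geq2C_0$. By Step~5 and~(\ref{psismall}),
\[ \chi(\Lambda Z_3+kZ_4)\geq-o(\Lambda)\Theta\qquad\text{and}\qquad|(\Lambda-\Lambda_0)\psi|=o(\Lambda)\Theta. \]
By~(\ref{crude}), the right-hand side of~(\ref{assembled}) is then at least $\Lambda_0\psi+\frac12\Lambda\Theta-o(\Lambda)\Theta$, and~(2) holds at these points too. Lemma~\ref{mainlemma}, and with it Theorem~\ref{mainthm}, is proved.\qed

\end{document}
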